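\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Gradient bounds for an arbitrary norm]{Sharp gradient bounds for the
subdifferential and the minimizers of the anisotropic $p$-capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
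Let $F$ be any norm in $\R^N$, possibly crystalline, and let $1<p<\infty$. We prove
that local minimizers of $\int F^p(\nabla u)$ are locally Lipschitz, with a constant
that depends only on $N$ and $p$. With a source term $f$, the gradient is locally
bounded if $f$ belongs to the Lorentz space $L^{N,N/(2N-1)}$. The second exponent is
optimal in every dimension and for every $p$; in particular, Stein's condition
$f\in L^{N,1}$ does not suffice. It follows that the anisotropic $p$-capacitary
function of an arbitrary compact set is locally Lipschitz away from the set. We also
obtain Lipschitz continuity up to the boundary, both for the Dirichlet problem with
$C^{1,\alpha}$ data and for capacitary functions under a Dini-type condition whose
exponent is optimal.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{The anisotropic $p$-capacity}
Let $N\ge2$ and $1<p<\infty$. Let $F$ be a norm in $\R^N$ with dual norm $F^\circ$, and
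let $\W_r(x)=\{y:F^\circ(y-x)<r\}$ be the corresponding Wulff shapes. The anisotropic
$p$-capacity of a compact subset $K$ of an open set $G$ is
\[
\operatorname{Cap}^F_p(K;G)=\inf\Big\{\int_GF^p(\nabla\zeta):\ \zeta\in C_c^\infty(G),\
\zeta\ge1\text{ on }K\Big\}.
\]
We ask nothing else of $F$, so its unit ball may have corners and facets. The
Euler--Lagrange equation then involves an unknown selection $z$ of
$\partial F(\nabla u)$:
\begin{equation}\label{eq}
-\dv\big(F^{p-1}(\nabla u)\,z\big)=f,\qquad F^\circ(z)\le1,\qquad
z\cdot\nabla u=F(\nabla u).
\end{equation}
Given an open set $D$ and $f\in L^1_\loc(D)$, we say that $u\in W^{1,p}_\loc(D)$
\emph{solves \eqref{eq}} if, for some measurable $z$, the first relation holds in the
sense of distributions and the other two hold a.e.

Cabezas-Rivas, Moll and Solera \cite{CMS} proved that \eqref{eq} describes the
subdifferential of the energy, for $f\in L^{p'}$ in bounded Lipschitz domains, together
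with a variant for exterior domains. They also proved that capacitary functions are
Lipschitz when $K$ satisfies a uniform interior Wulff shape condition. That proof
carries a gradient bound inwards from the boundary, so it gives no information without
such a condition. Our aim is to show that \eqref{eq} controls the gradient locally,
whatever the norm, and to find the optimal assumption on $f$.

\subsection{The subdifferential and the interior gradient bound}
Throughout the paper
\[
s:=\frac{N}{2N-1}.
\]
Given a Wulff shape $\W_R=\W_R(x_0)$ and $0<\tau\le1$, we write
\[
f^{**}(\tau)=\sup\Big\{\fint_E|f|:\ E\subset\W_R,\ |E|=\tau|\W_R|\Big\}.
\]

\begin{theorem}\label{main}
Let $F$ be any norm, $D\subset\R^N$ any open set, $u\in W^{1,p}_\loc(D)$ and
$f\in L^1_\loc(D)$. The following are equivalent:
\begin{itemize}
\item[(a)] $\frac1p\int_D\big[F^p(\nabla u+\nabla\zeta)-F^p(\nabla u)\big]\ge\int_Df\zeta$
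for all $\zeta\in C_c^\infty(D)$.
\item[(b)] $u$ solves \eqref{eq} in $D$.
\end{itemize}
If they hold, then for every $\W_R\Subset D$ and every $t\in[0,\frac12]$,
\begin{equation}\label{est}
F(\nabla u)\le C\Big(\fint_{\W_R}F^p(\nabla u)\Big)^{\frac1p}
+C\Big(\int_t^1\big(R\,\tau^{\frac1N}f^{**}(\tau)\big)^s\,\frac{d\tau}{\tau}
\Big)^{\frac1{s(p-1)}}
\end{equation}
in $\W_{R/2}$, outside a set of measure at most $t|\W_R|$. The constant $C$ depends only
on $N$ and $p$.
\end{theorem}

In the setting of \cite[Theorem 1.1]{CMS}, condition (a) says that $pf$ belongs to the
subdifferential of the energy at $u$. The extension of the equivalence to general $D$
and $f$ is routine convex duality. The new content is \eqref{est}.

\begin{corollary}\label{cor}
Let $F$ be any norm and let $u$ solve \eqref{eq} in $D$.
\begin{itemize}
\item[(a)] If $f\in L^{N,s}_\loc(D)$, then $u$ is locally Lipschitz. This includes
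$f\in L^q_\loc(D)$ with $q>N$.
\item[(b)] If $f\in L^q_\loc(D)$ with $1<q<N$, then
$|\nabla u|^{p-1}\in L^{Nq/(N-q)}_\loc(D)$.
\item[(c)] If $f=0$ and $u\ge0$, then
$F(\nabla u)\le C(N,p)\,u/\dist_{F^\circ}(\cdot,\partial D)$ a.e.\ in $D$.
\end{itemize}
\end{corollary}

The conclusion of (a) cannot be strengthened. Indeed, for $F=\|\cdot\|_\infty$ and any
$1$-Lipschitz function $g$, the function $x_1+g(x_2)$ solves \eqref{eq} with $f=0$ and
$z=e_1$. Nor can the hypothesis be weakened in the Lorentz scale.

\begin{theorem}\label{sharp}
Let $N\ge2$, $1<p<\infty$ and $F=\|\cdot\|_\infty$. There is a solution of \eqref{eq} in
$\R^N$ such that $f\in L^{N,\gamma}(\R^N)$ for every $\gamma>s$, while $\nabla u$ is
essentially unbounded near the origin.
\end{theorem}

For the $p$-Laplacian the optimal space is $L^{N,1}$, as in Stein's theorem; see Kuusi
and Mingione \cite{KM} and, for global bounds with uniformly elliptic norms, Antonini
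and Cianchi \cite{AC}. Since $s<1$, this condition does not extend to all norms. It
already fails for the orthotropic $p$-Laplacian with $p>2$ (Remark \ref{ortho}).

To our knowledge, Corollary \ref{cor}(a) is new even for $f=0$. Earlier interior
Lipschitz bounds rely on ellipticity or on a special structure. For smooth, uniformly
elliptic norms they are classical \cite{To}, and Marino and Mosconi \cite{MM} reached
all convex integrands with bounded ellipticity ratio. The orthotropic case
$F=\|\cdot\|_p$ was treated by Bousquet, Brasco, Leone and Verde \cite{BBLV} for $p\ge2$
and $f$ in a Sobolev space, by Demengel \cite{De} for bounded $f$, and by Bousquet,
Brasco and Leone \cite{BBL} for $p<2$. Lee, Ok and Stroffolini \cite{LOS} recently
extended \cite{BBLV} to Orlicz growth. Cheng--Yau estimates such as Corollary
\ref{cor}(c) are known in Finsler geometry \cite{Xia}, with constants that depend on the
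uniform convexity and smoothness of the norm.

The proof of \eqref{est} has three steps. Write $\rho=F(\nabla u)$ and
$\sigma=\rho^{p-1}z$.

First, we estimate the single derivative $\sigma\cdot\nabla\rho$ in $L^2$ on the sets
$\{\rho>\kappa\}$. We start from a divergence identity for $\sigma$ that is familiar
from \cite{CM,MM}; the paper \cite{MM} also runs De Giorgi's iteration on these sets.
In our case homogeneity gives ellipticity in the direction of $\sigma$, and an
integration by parts removes $D^2F$ from the error terms.

Second, one directional derivative is not enough for the Sobolev inequality. In its
place we pair the field $(\rho-\kappa)_+\sigma$ with $\nabla(u-\tilde u)$, where
$\tilde u$ is the $\kappa$-Lipschitz envelope of $u$. This produces the exponent $s$ and
settles the case of bounded $f$.

Third, an $L^1$-penalized problem replaces $u$ by a solution with bounded datum that
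agrees with $u$ outside a small set. This is a nonlinear form of partial balayage, which
has recently been used in place of the Calder\'on--Zygmund decomposition for linear
operators; see \cite{Ou,SS} and the references there. It lets us reach the endpoint also
when $N=2$, where $L^2$ averages of $f$ would lose a logarithm.

\subsection{Regularity up to the boundary}
We begin with the Dirichlet problem. No convexity and no bounded slope condition are
required.

\begin{theorem}\label{dirichlet}
Let $F$ be any norm and $0<\alpha<1$. Let $\Omega$ be a bounded $C^{1,\alpha}$ domain,
$\varphi\in C^{1,\alpha}(\overline\Omega)$ and $f\in L^q(\Omega)$ with $q>N$. Then every
solution $u\in\varphi+W^{1,p}_0(\Omega)$ of \eqref{eq} is Lipschitz in
$\overline\Omega$.
\end{theorem}

We do not claim that these hypotheses are minimal. For capacitary functions we can be
more precise.

\begin{definition}\label{WD}
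A closed set $S$ satisfies the \emph{Wulff--Dini condition} if there are $r_0>0$ and a
nondecreasing $\omega:(0,r_0]\to(0,1]$ with
\begin{equation}\label{dini}
\int_0^{r_0}\sqrt{\omega(r)}\,\frac{dr}r<\infty
\end{equation}
such that, for all $x\in\partial S$ and $0<r\le r_0$, some $y$ satisfies
$\W_r(y)\subset S$ and $F^\circ(x-y)\le r(1+\omega(r))$.
\end{definition}

The hypothesis of \cite{CMS} corresponds to $\omega\equiv0$. It fails for a Euclidean
ball when $\W_1$ is a cube. By contrast, Definition \ref{WD} covers, for every norm, the
closures of bounded $C^{1,\alpha}$ domains and the complements of open convex sets
(Remark \ref{examples}).

Suppose that $G$ is bounded or that $p<N$. A \emph{capacitary function} of $(K,G)$ is a
minimizer of $\int F^p(\nabla u)$ in $\mathcal K$, the closure for the norm
$\|\nabla\cdot\|_{L^p}$ of $\{\zeta\in C_c^\infty(G):\zeta=1\text{ near }K\}$. By
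truncation and mollification, its energy is $\operatorname{Cap}_p^F(K;G)$.

\begin{theorem}\label{capacity}
Let $F$ be any norm, $K\subset G$ any compact set, and $D=G\setminus K$. There is exactly
one capacitary function $u$, and:
\begin{itemize}
\item[(a)] $u$ is locally Lipschitz in $D$, and a.e.\ in $D$
\[
F(\nabla u)\le C(N,p)\,\frac{\min\{u,1-u\}}{\dist_{F^\circ}(\cdot,\partial D)}.
\]
\item[(b)] If $K$ and $\R^N\setminus G$ satisfy the Wulff--Dini condition, then $u$ is
Lipschitz in $\R^N$.
\end{itemize}
Part {\rm(b)} is false if $\sqrt\omega$ in \eqref{dini} is replaced by $\omega^\theta$
with $\theta>\frac12$.
\end{theorem}

The uniqueness is not new. It follows from an argument of Cheeger \cite{Ch}, which we
recall, and it was obtained for capacitary functions in \cite{CMS2}.

\subsection{Structure of the paper}
Section \ref{s:back} collects standard facts. Section \ref{s:sub} contains the
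equivalence in Theorem \ref{main} and the comparison principle. We prove \eqref{est} in
Sections \ref{s:bdd} and \ref{s:gen}, Theorem \ref{dirichlet} in Section \ref{s:dir},
and Theorem \ref{capacity} in Section \ref{s:cap}. The counterexamples are in Appendix
\ref{s:app}.

\section{Notation and background material}\label{s:back}

\subsection{Anisotropies and Wulff shapes}
We have $x\cdot\xi\le F^\circ(x)F(\xi)$. Moreover, $z\in\partial F(\xi)$ if and only if
$F^\circ(z)\le1$ and $z\cdot\xi=F(\xi)$. Almost everywhere,
\begin{equation}\label{radial}
F(\nabla F^\circ(x))=1,\qquad \frac{x}{F^\circ(x)}\in\partial F(\nabla F^\circ(x)),\qquad
\dv\frac{x}{F^\circ(x)}=\frac{N-1}{F^\circ(x)}.
\end{equation}
Theorem \ref{main} and Corollary \ref{cor} are invariant under affine changes of
variables, the norm being transformed accordingly. By John's theorem we may therefore
assume in their proofs that
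\begin{equation}\label{john}
|\xi|\le F(\xi)\le\sqrt N\,|\xi|.
\end{equation}
In Sections \ref{s:bdd} and \ref{s:gen}, constants depend only on $N$ and $p$. If $u$
solves \eqref{eq} with datum $f$ and $k>0$, then $u/k$ solves it with datum $k^{1-p}f$,
and $u(k\,\cdot)/k$ with datum $kf(k\,\cdot)$. In $U\Subset D$, any bounded function in
$W^{1,p}_0(U)$ is an admissible test function.

We call $F$ \emph{regular} if, away from the origin, it is $C^\infty$ and $D^2(F^2)$ is
positive definite. For every norm $F$ there are regular norms $F_n$ with
\begin{equation}\label{approx}
F_n\le F\le(1+\tfrac1n)F_n.
\end{equation}
To find them, smooth $F$ as in \cite[Section 3.4]{Sch}, add a small multiple of
$|\xi|^2$ to its square, and rescale.

\subsection{Rearrangements}
The function $f^{**}$ is nonincreasing and $\tau f^{**}(\tau)$ is nondecreasing. We have
$f\in L^{N,\gamma}(\W_R)$ if and only if
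$\int_0^1(\tau^{1/N}f^{**}(\tau))^\gamma\,d\tau/\tau<\infty$. The same space is obtained
with the decreasing rearrangement $f^*$ in place of $f^{**}$.

\subsection{Classical regularity theory}
We use the following facts.
\begin{itemize}
\item[(F1)] If $F$ is regular and $f$ is bounded, solutions of \eqref{eq} are locally
bounded and of class $C^1$ \cite{To}. By difference quotients they belong to
$W^{2,2}_\loc(\{\nabla u\ne0\})$, since the equation is locally uniformly elliptic on
that open set. We use this only qualitatively.
\item[(F2)] For any norm, testing with $\eta^p(u-c)$, where $\eta$ is a cutoff, gives
for bounded solutions and $c\in\R$
\[
\fint_{\W_{R}}F^p(\nabla u)\le C\fint_{\W_{2R}}\big(R^{-p}|u-c|^p+|f||u-c|\big).
\]
If $f=0$, $u\ge0$ and $\W_{4R}\subset D$, then
$\sup_{\W_{2R}}u\le C\inf_{\W_{2R}}u$. This Harnack inequality uses only the growth
bounds \eqref{john} \cite[Chapter 7]{Gi}, so in both cases $C=C(N,p)$.
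\item[(F3)] \cite[Lemma 6.1]{Gi} Let $y\ge0$ be bounded on $[r,R]$, $0<\vartheta<1$,
$\beta>0$ and $A,B\ge0$. If $y(r')\le\vartheta y(r'')+A(r''-r')^{-\beta}+B$ whenever
$r\le r'<r''\le R$, then $y(r)\le C(\vartheta,\beta)\big(A(R-r)^{-\beta}+B\big)$.
\end{itemize}

\section{Characterization of the subdifferential and comparison}\label{s:sub}

\begin{proof}[Proof of the equivalence in Theorem \ref{main}]
Condition (b) implies (a) by convexity. Assume (a). Let $d\mu=F^{p-1}(\nabla u)\,dx$ and
let $F'(\xi;\cdot)$ be the one-sided directional derivative of $F$ at $\xi$. The
functional $P(\Psi)=\int_DF'(\nabla u;\Psi)\,d\mu$ is sublinear and bounded on
$L^1(\mu;\R^N)$. Replacing $\zeta$ by $t\zeta$ in (a) and letting $t\downarrow0$, we get
$\int f\zeta\le P(\nabla\zeta)$.

Hence $\nabla\zeta\mapsto\int f\zeta$ is well defined on a subspace of $L^1(\mu;\R^N)$.
By the Hahn--Banach theorem it extends to a linear functional below $P$, which is
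represented by some $z\in L^\infty(\mu;\R^N)$. Testing with $\Psi=\xi\chi_E$ shows that,
$\mu$-a.e., $z\cdot\xi\le F'(\nabla u;\xi)$ for all $\xi$. This means that
$z\in\partial F(\nabla u)$. Setting $z=0$ where $\nabla u=0$, we obtain (b).
\end{proof}

\begin{lemma}\label{comp}
The energy $\int F^p(\nabla u)$ has at most one minimizer in $\mathcal K$, and at most
one in $\varphi+W^{1,p}_0(U)$ for $U$ open and bounded. Moreover, if
$u,v\in W^{1,p}(U)$ solve \eqref{eq} with $f=0$ and $(u-v)_+\in W^{1,p}_0(U)$, then
$u\le v$.
\end{lemma}

\begin{proof}
We follow \cite{Ch}. Let $u,v$ be minimizers in one of these convex classes. Comparison
with $(u+v)/2$ and the strict convexity of $t^p$ give $F(\nabla u)=F(\nabla v)$ a.e.

For $t\in\mathbb Q$, the median $w=\med(u,v,t)$ belongs to the same class. We have
$F(\nabla w)\le F(\nabla u)$ a.e., and $\nabla w=0$ a.e.\ on the set where $t$ lies
strictly between $u$ and $v$. By minimality, $\nabla u=\nabla v=0$ a.e.\ on that set.
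These sets cover $\{u\ne v\}$. Thus $\nabla u=\nabla v$ a.e., and $u=v$.

For the last claim, $\min(u,v)$ competes with $u$ and $\max(u,v)$ competes with $v$. The
sum of their energies equals that of $u$ and $v$. So $\min(u,v)$ is a minimizer, and it
equals $u$.
\end{proof}

\section{Gradient bounds for regular norms and bounded data}\label{s:bdd}

In this section $F$ is regular and satisfies \eqref{john}. The function $u$ solves
\eqref{eq} near $\overline{\W_R}$, with $|f|\le\lambda$. We put
\[
\rho=F(\nabla u),\qquad \sigma=\rho^{p-1}\nabla F(\nabla u),\qquad
M(r)=\sup_{\W_r}\rho .
\]
In Lemmas \ref{cacc}--\ref{level} we assume that $M(R)\le2$. We fix $\kappa\ge1$ and
write
\[
g=(\rho-\kappa)_+\in[0,1],\qquad E=\{\rho>\kappa\}\cap\W_R.
\]
Given $0<r<R$, we set $\Lambda=\lambda+(R-r)^{-1}$. We choose $\eta\in C_c^\infty(\W_R)$
with $0\le\eta\le1$, $\eta=1$ on $\W_r$ and $|\nabla\eta|^2+|D^2\eta|\le C(R-r)^{-2}$.

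\subsection{An energy inequality in the direction of the flux}

\begin{lemma}\label{cacc}
$\displaystyle\int\eta^2(\sigma\cdot\nabla g)^2\le C\Lambda^2|E|$.
\end{lemma}

\begin{proof}
By (F1), $\sigma$ and $\rho$ are continuous, and of class $W^{1,2}$ near the support of
$\eta g$. There $D\sigma=A\,D^2u$, where
\[
A=D^2(F^p/p)(\nabla u)=(p-1)\rho^{p-2}\,\nabla F\otimes\nabla F+\rho^{p-1}D^2F .
\]
Since $A\ge0$, we have $\tr\big((D\sigma)^2\big)=|A^{1/2}D^2u\,A^{1/2}|^2\ge0$. Next,
$D^2u\,\sigma=\rho^{p-1}\nabla\rho$ and $D^2F\ge0$, so
\begin{equation}\label{good}
(D\sigma)\sigma\cdot\nabla g=\rho^{p-1}A\nabla g\cdot\nabla g
\ge\frac{p-1}{\rho}(\sigma\cdot\nabla g)^2\ge\frac{p-1}2(\sigma\cdot\nabla g)^2 .
\end{equation}
Smooth vector fields satisfy
\[
\dv\big[(D\sigma)\sigma-\sigma\dv\sigma\big]=\tr\big((D\sigma)^2\big)-(\dv\sigma)^2 .
\]
We test this identity with $\eta^2g$, which is justified by mollifying $\sigma$. As
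$\dv\sigma=-f$, we obtain
\begin{equation}\label{tested}
\int\big[(D\sigma)\sigma+f\sigma\big]\cdot\big(\eta^2\nabla g+g\nabla\eta^2\big)
\le\int\eta^2gf^2 .
\end{equation}
The only term that contains $D\sigma$, apart from the one in \eqref{good}, can be
integrated by parts:
\[
\int g\,(D\sigma)\sigma\cdot\nabla\eta^2
=-\int(\sigma\cdot\nabla g-gf)\,\sigma\cdot\nabla\eta^2
-\int g\,D^2(\eta^2)\sigma\cdot\sigma .
\]
Since $|\sigma|\le C$ and $g\le1$, inequalities \eqref{good} and \eqref{tested} give
\[
\frac{p-1}2\int\eta^2(\sigma\cdot\nabla g)^2
\le C\Lambda\int_E\eta\,|\sigma\cdot\nabla g|+C\Lambda^2|E| .
\]
Young's inequality concludes the proof.
\end{proof}

\subsection{A substitute for the Sobolev inequality}
The next lemma does not use the equation.

\begin{lemma}\label{envelope}
There is a Lipschitz function $\tilde u$ on $\W_R$ with $F(\nabla\tilde u)\le\kappa$
a.e.\ and
\[
|u-\tilde u|\le C\Big(\int_{\W_R}g\Big)^{1/N}.
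\]
\end{lemma}

\begin{proof}
Centre $\W_R$ at the origin and define $\delta$ by $|\W_1|\delta^N=\int_{\W_R}g$. Then
$\delta\le R$. If $\delta=0$, take $\tilde u=u$. Otherwise let $x\ne y$ in $\W_R$, and put
$x'=(1-\delta/R)x$ and $y'=(1-\delta/R)y$. Write $x'-y'=\ell e$ with $F^\circ(e)=1$ and
$0\le\ell\le F^\circ(x-y)$.

For $h\in\W_\delta$, the segment from $y'+h$ to $x'+h$ lies in $\W_R$. Its endpoints are
within $F^\circ$-distance $2\delta$ of $y$ and $x$. Since $\rho\le2$ and
$\rho\le\kappa+g$,
\[
u(x)-u(y)\le8\delta+\kappa\ell+\int_0^\ell g(y'+h+te)\,dt .
\]
Now average over $h\in\W_\delta$. A given point belongs to $\W_\delta(y'+te)$ only for
$t$ in an interval of length at most $2\delta$. Hence the average of the last term is at
most $2\delta|\W_\delta|^{-1}\int_{\W_R}g=2\delta$, and
\[
u(x)-u(y)\le\kappa F^\circ(x-y)+10\delta .
\]
So $\tilde u(x)=\inf_{y\in\W_R}\{u(y)+\kappa F^\circ(x-y)\}$ satisfies
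$0\le u-\tilde u\le10\delta$.
\end{proof}

\begin{lemma}\label{level}
If $a>0$ and $|E|\le a$, then $\displaystyle\int_{\W_r}g\le Ca\,(a^{1/N}\Lambda)^s$.
\end{lemma}

\begin{proof}
Let $X=\eta g\sigma$. Then
$\dv X=\eta\,\sigma\cdot\nabla g+g\,\sigma\cdot\nabla\eta-\eta gf$, so Lemma \ref{cacc}
and the Cauchy--Schwarz inequality give $\int|\dv X|\le C\Lambda a$. On $E$ we have
\[
\sigma\cdot\nabla(u-\tilde u)\ge\rho^p-\rho^{p-1}\kappa\ge g .
\]
By Lemma \ref{envelope},
\[
\int_{\W_r}g^2\le\int X\cdot\nabla(u-\tilde u)=-\int(u-\tilde u)\dv X
\le C\Lambda a\Big(\int_{\W_R}g\Big)^{1/N}.
\]
Set $y(r)=a^{-1}\int_{\W_r}g$, so that $y(r)^2\le a^{-1}\int_{\W_r}g^2$. Young's
inequality yields
\[
y(r)\le C(a^{1/N}\Lambda)^{\frac12}\,y(R)^{\frac1{2N}}
\le\tfrac12\,y(R)+C(a^{1/N}\Lambda)^s,
\]
because $\frac12\cdot\frac{2N}{2N-1}=s$. The same inequality holds for any pair of
intermediate radii $r'<r''$, with $\lambda+(r''-r')^{-1}$ in place of $\Lambda$. We
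conclude by (F3).
\end{proof}

\subsection{De Giorgi's iteration}

\begin{proposition}\label{DG}
\begin{itemize}
\item[(a)] Let $k,a>0$. If $M(R)\le2k$ and $|\{\rho>k\}\cap\W_R|\le a$, then for $0<r<R$
\[
M(r)\le k+Ck\Big[a^{1/N}\Big(\lambda k^{1-p}+\frac1{R-r}\Big)\Big]^s .
\]
\item[(b)] If $u$ solves \eqref{eq} in $\W_1$ with $|f|\le\lambda$, then
$M(\frac34)\le C\int_{\W_1}\rho+C\lambda^{1/(p-1)}$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Dividing $u$ by $k$, we may assume that $k=1$. Put $\Theta=a^{1/N}\Lambda$,
$r_i=r+2^{-i}(R-r)$, $a_i=4^{-Ni}a$ and $\kappa_0=1$. Suppose that
$|\{\rho>\kappa_i\}\cap\W_{r_i}|\le a_i$, which is true for $i=0$. By Lemma \ref{level},
\[
\int_{\W_{r_{i+1}}}(\rho-\kappa_i)_+\le C'a_i(2^{-i}\Theta)^s .
\]
Let $\kappa_{i+1}=\kappa_i+4^NC'(2^{-i}\Theta)^s$. Chebyshev's inequality gives
$|\{\rho>\kappa_{i+1}\}\cap\W_{r_{i+1}}|\le a_{i+1}$. Therefore
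$M(r)\le\lim\kappa_i\le1+C\Theta^s$.

(b) Let $\frac34\le r'<r''\le\frac78$ and
\[
k=\max\Big\{\tfrac12M(r''),\ \lambda^{\frac1{p-1}},\
\frac{C_0}{(r''-r')^N}\int_{\W_1}\rho\Big\}.
\]
We may assume that $k>0$. By Chebyshev's inequality, (a) applies with
$a=(r''-r')^N/C_0$, and the bracket is at most $2C_0^{-1/N}$. For $C_0$ large we get
\[
M(r')\le\tfrac32k\le\tfrac34M(r'')+\tfrac32\lambda^{\frac1{p-1}}
+\frac{3C_0}{2(r''-r')^N}\int_{\W_1}\rho .
\]
The function $M$ is bounded on $[\frac34,\frac78]$ by (F1), so (F3) applies.
\end{proof}

\section{General data and general norms}\label{s:gen}

\subsection{Reduction to bounded data}

\begin{lemma}\label{CZ}
Let $F$ be regular, and let $u\in W^{1,p}(\W_1)$ solve \eqref{eq} with
$f\in L^1(\W_1)$. Let $0<t\le1$ and $\lambda>f^{**}(t)$. There is
$h\in u+W^{1,p}_0(\W_1)$ that solves \eqref{eq} with a datum $\tilde f$ and satisfies
\[
|\tilde f|\le\lambda,\qquad \int_{\W_1}F^p(\nabla h)\le\int_{\W_1}F^p(\nabla u),\qquad
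|\{h\ne u\}|\le t|\W_1| .
\]
\end{lemma}

\begin{proof}
Let $h$ minimize $\int_{\W_1}\big(\frac1pF^p(\nabla h)+\lambda|h-u|\big)$ in
$u+W^{1,p}_0(\W_1)$. Comparison with $u$ gives the energy bound. Let $\sigma$ and
$\sigma_h$ be the values of $\nabla(F^p/p)$ at $\nabla u$ and $\nabla h$.

By minimality, $|\int\sigma_h\cdot\nabla\zeta|\le\lambda\int|\zeta|$ for all
$\zeta\in W^{1,p}_0(\W_1)$. Hence $-\dv\sigma_h=\tilde f$ with $|\tilde f|\le\lambda$. The
variations $h+\varepsilon(u-h)$ give $\int\tilde f(u-h)\ge\lambda\int|u-h|$. Thus
$\tilde f=\lambda\operatorname{sign}(u-h)$ a.e.\ on $Z=\{h\ne u\}$.

Test the difference of the two equations with the bounded function
$\zeta_\varepsilon=\med(-1,(u-h)/\varepsilon,1)$. By monotonicity,
\[
0\le\int(\sigma-\sigma_h)\cdot\nabla\zeta_\varepsilon=\int(f-\tilde f)\zeta_\varepsilon .
\]
As $\varepsilon\to0$ we find $\lambda|Z|\le\int_Z|f|$. If $|Z|>t|\W_1|$, this would give
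$\lambda\le f^{**}(t)$, a contradiction.
\end{proof}

\subsection{Proof of \eqref{est} for regular norms}
It suffices to treat $t>0$, since the case $t=0$ follows by letting $t\downarrow0$. We
may assume \eqref{john} and $R=1$. After multiplying $u$ by a constant, we may also
assume that the right-hand side of \eqref{est}, taken with $C=1$, equals $1$.

Let $t_j=4^{-Nj}$, and let $n$ be the first index with $t_n\le t$. For $0\le j\le n$ put
\[
\lambda_j=f^{**}(t_j)+1,\qquad b_j=4^{-j}\lambda_j+2^{-j}.
\]
The function $\tau^{1/N}f^{**}(\tau)$ changes by a bounded factor when $\tau$ does, and
$t\le\frac12$. Therefore
\begin{equation}\label{sum}
\sum_{j=0}^nb_j^s\le C .
\end{equation}
Let $h_j$ be given by Lemma \ref{CZ} for $t_j$ and $\lambda_j$. Write
$\rho_j=F(\nabla h_j)$ and $M_j(r)=\sup_{\W_r}\rho_j$. Since $\rho_n=F(\nabla u)$ outside
a set of measure $t|\W_1|$, it is enough to prove that $M_n(\frac12)\le C$. By
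\eqref{sum}, $\lambda_j\le C4^j$, so Proposition \ref{DG}(b) gives the rough bound
\begin{equation}\label{rough}
M_j(\tfrac34)\le C_1\,4^{j/(p-1)}.
\end{equation}

Let $r_j=\frac12+2^{-j}$. Suppose that $2\le j<n$ and $M_j(r_j)\le k_j$ for some
$k_j>0$. We have $\rho_{j+1}=\rho_j$ outside a set of measure $2t_j|\W_1|$. So
Proposition \ref{DG}(a) applies to $h_{j+1}$ with $a=2t_j|\W_1|$ and gives
\begin{equation}\label{step}
M_{j+1}(r')\le k+C_2k\Big[b_{j+1}k^{1-p}+\frac{4^{-j}}{r''-r'}\Big]^s
\end{equation}
whenever $0<r'<r''\le r_j$, $k\ge k_j$ and $M_{j+1}(r'')\le2k$.

We now fix three constants that depend only on $N$ and $p$. First choose $L\ge1$ with
$C_2(2/L)^s\le\frac12$, and put $m_j=\lfloor2^{j-2}/L\rfloor$. Then choose $J\ge2$ with
\[
(3/4)^{m_j}\,C_1\,4^{(j+1)/(p-1)}\le1\qquad\text{for all }j\ge J.
\]
Finally, using \eqref{sum}, choose $k_J\ge\max\{1,C_14^{J/(p-1)}\}$ with
$k_J^{p-1}\ge Lb_j$ for all $j\le n$. If $n\le J$, then \eqref{rough} finishes the proof.
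Otherwise we define
\[
k_{j+1}=k_j\big(1+C_2(9b_{j+1})^s\big),\qquad J\le j<n .
\]

\smallskip\noindent\textbf{Claim.} \emph{$M_j(r_j)\le k_j$ for $J\le j\le n$.}
\smallskip

For $j=J$ this follows from \eqref{rough}. Assume it for some $j<n$. Apply \eqref{step}
with $r'=r''-L4^{-j}$ and $k=\max\{k_j,\frac12M_{j+1}(r'')\}$. The bracket is at most
$2/L$, so
\[
M_{j+1}(r''-L4^{-j})\le\max\big\{\tfrac32k_j,\ \tfrac34M_{j+1}(r'')\big\}.
\]
We use this $m_j$ times, starting from $r''=r_j$. The radius decreases by at most
$2^{-j-2}$ in total. By \eqref{rough} and the choice of $J$,
\[
M_{j+1}(r_j-2^{-j-2})\le\tfrac32k_j .
\]
We may now apply \eqref{step} with $k=k_j$, $r''=r_j-2^{-j-2}$ and $r'=r_{j+1}$. The
bracket is at most $b_{j+1}+4\cdot2^{-j}\le9b_{j+1}$, and the claim follows.

By \eqref{sum}, $M_n(\frac12)\le k_n\le k_J\exp\big(C\sum b_j^s\big)\le C$. \qed

\subsection{Proof of \eqref{est} for an arbitrary norm}
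Let $\rho=F(\nabla u)$ and $\sigma=\rho^{p-1}z$, and take $F_n$ as in \eqref{approx}. Let
$u_n$ minimize
\[
w\mapsto\int_{\W_R}\Big(\frac1pF_n^p(\nabla w)-\sigma\cdot\nabla w\Big)
\quad\text{in }u+W^{1,p}_0(\W_R).
\]
Put $\rho_n=F_n(\nabla u_n)$ and $\sigma_n=\nabla(F_n^p/p)(\nabla u_n)$. Then $u_n$ solves
\eqref{eq} for the norm $F_n$ with the same $f$, and
$\int(\sigma_n-\sigma)\cdot\nabla(u_n-u)=0$. By \eqref{approx},
\[
\sigma_n\cdot\nabla u\le\rho_n^{p-1}\rho,\qquad
\sigma\cdot\nabla u_n\le(1+\tfrac1n)\rho^{p-1}\rho_n .
\]
Consequently
\[
\int_{\W_R}(\rho_n^{p-1}-\rho^{p-1})(\rho_n-\rho)\le\frac1n\int_{\W_R}\rho^{p-1}\rho_n .
\]
Thus $\rho_n$ is bounded in $L^p$ and the left-hand side tends to zero. For
$\varepsilon>0$ and $a,b\ge0$ we have
$|a-b|^p\le\varepsilon b^p+C_\varepsilon(a^{p-1}-b^{p-1})(a-b)$. It follows that
$\rho_n\to\rho$ in $L^p(\W_R)$, and a.e.\ along a subsequence.

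The Wulff shapes $\W^n_r$ of $F_n$ satisfy
$\W_{nr/(n+1)}\subset\W_r^n\subset\W_r$. In particular, the function $f^{**}$ relative to
$\W^n_R$ is at most $2^N$ times the one relative to $\W_R$. We apply \eqref{est} to $u_n$
in $\W_R^n$ and pass to the limit, using Fatou's lemma for the exceptional sets. This
completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) is \eqref{est} with $t=0$. Part (c) follows from \eqref{est} and (F2), applied
in Wulff shapes whose radius is a fixed fraction of the distance to $\partial D$.

For (b), let $q^*=Nq/(N-q)$. Since $q\ge s$ and $q>1$, Hardy's inequalities give
\[
\int_0^1t^{q/q^*}\Big(\int_t^1\big(\tau^{1/N}f^{**}(\tau)\big)^s\frac{d\tau}\tau
\Big)^{q/s}\frac{dt}t\le C\int_0^1f^{**}(t)^q\,dt\le C\fint_{\W_R}|f|^q ,
\]
where $C$ also depends on $q$. By \eqref{est},
$F^{p-1}(\nabla u)\in L^{q^*,q}(\W_{R/2})\subset L^{q^*}(\W_{R/2})$.
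\end{proof}

\section{Lipschitz regularity for the Dirichlet problem}\label{s:dir}

We assume the hypotheses of Theorem \ref{dirichlet}. Constants may now depend on all the
data. Extend $\varphi$ to $C^{1,\alpha}(\R^N)$. Choose $d\in C^{1,\alpha}(\R^N)$ with
$\Omega=\{d>0\}$ and $\nabla d\ne0$ on $\partial\Omega$, so that $d$ is comparable in
$\Omega$ to the distance from $\partial\Omega$. The solution $u$ is bounded, by
Stampacchia's truncation method, and continuous in $\Omega$, by Corollary \ref{cor}. Put
\[
m(T)=\sup\{u(x)-\varphi(x):0<d(x)\le T\}.
\]

\begin{lemma}\label{slab}
There are $T_0,M_0,\beta>0$ such that, if $T\le T_0$, $M\ge M_0$ and $m(T)\le MT$, then
$m(T/2)\le(1+T^\beta)MT/2$.
\end{lemma}

\begin{proof}
We take $T_0$ small and $M_0$ large as needed; no constant below depends on $T$ or $M$.
Fix a point where $0<d\le T/2$, and translate it to the origin.

\emph{Step 1: an approximate barrier.} Let
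\[
\psi=\varphi+Md,\qquad\nu=\nabla d(0),\qquad\xi=\nabla\psi(0),\qquad\mu=F(\xi),\qquad
e\in\partial F(\xi).
\]
Then $1\le cM\le\mu\le CM$ and $\nu\cdot e=(\mu-e\cdot\nabla\varphi(0))/M\ge c$. Let
$\beta_1=\alpha/(2+\alpha)$ and $r=T^{1-\beta_1}$, so that
$r^{1+\alpha}=T^{1+\beta_1}$. In the set $U=\{0<d<T\}\cap\W_{3r}(0)$ we have
\begin{equation}\label{geom}
|\nu\cdot x|\le CT,\qquad\nu\cdot(x+re)\ge cr,\qquad cr\le F^\circ(x+re)\le4r .
\end{equation}
Define
\[
b(x)=\psi(0)+\mu\big(F^\circ(x+re)-r\big)+C_0Mr^{1+\alpha}.
\]
Since $\mu F^\circ(x+re)\ge\xi\cdot x+\mu r$, we have $b\ge\psi$ in $\overline U$ for a
suitable $C_0$. On $\partial\W_{3r}(0)$ we have
$b\ge\varphi(0)+\mu r\ge\varphi+MT$. Thus $b\ge\varphi$ in $\overline U$, and
$b\ge\varphi+MT$ on $\partial U\cap\Omega$. As $m(T)\le MT$, it follows that
\[
v:=(u-b)_+/\mu\in W^{1,p}_0(U).
\]

\emph{Step 2: pointwise inequalities.} Let $z_0=(x+re)/F^\circ(x+re)$. By \eqref{radial}
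and \eqref{geom}, $F(\nabla b)=z_0\cdot\nabla b=\mu$ and $0\le\dv z_0\le C/r$ in $U$. Put
$\rho=F(\nabla u)/\mu$ and $\tau=z_0\cdot\nabla u/\mu\le\rho$. Then
\[
Q:=(\rho^{p-1}z-z_0)\cdot\frac{\nabla(u-b)}\mu\ge(\rho^{p-1}-1)(\rho-1)+(\rho-\tau).
\]
The first term on the right is at least $c\min\{|\rho-1|,|\rho-1|^2\}$, and the second
is nonnegative. On $\{v>0\}$ we have $z_0\cdot\nabla v=\tau-1$. Hence on that set, for
every $\varepsilon\in(0,1]$,
\begin{equation}\label{pointwise}
|\nabla v|\le C(1+Q),\qquad|z_0\cdot\nabla v|\le\varepsilon+CQ/\varepsilon .
\end{equation}

\emph{Step 3: level sets of $v$.} For $\kappa\ge0$ let $v_\kappa=(v-\kappa)_+$ and
$E=\{v>\kappa\}$. By \eqref{geom}, the field $(\nu\cdot x)(x+re)$ has divergence at least
$cr$ in $U$. It equals $z_0$ times a factor of modulus at most $CTr$. Integration by
parts gives
\begin{equation}\label{poinc}
\int v_\kappa\le CT\int|z_0\cdot\nabla v_\kappa| .
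\end{equation}
We test the equation with $v_\kappa$, and use \eqref{poinc} and the Sobolev inequality in
$W^{1,1}_0$:
\[
\int_EQ=\int(\mu^{1-p}f+\dv z_0)\,v_\kappa
\le C\Big(\|f\|_{L^N(U)}+\frac Tr\Big)\int|\nabla v_\kappa|
\le\varepsilon^2\int|\nabla v_\kappa| .
\]
Here $\varepsilon=T^{\beta_2}$ with $\beta_2>0$ small, which is possible because
$\|f\|_{L^N(U)}\le Cr^{1-N/q}$. Together with \eqref{pointwise}, this gives in turn
\[
\int|\nabla v_\kappa|\le C|E|,\qquad\int_EQ\le C\varepsilon^2|E|,\qquad
\int|z_0\cdot\nabla v_\kappa|\le C\varepsilon|E| .
\]
By \eqref{poinc} and the Sobolev inequality,
$\int v_\kappa\le C|E|\min\{\varepsilon T,|E|^{1/N}\}$. So raising $\kappa$ by
$2C\min\{\varepsilon T,|E|^{1/N}\}$ at least halves $|E|$. Starting from $\kappa=0$, we
obtain
\[
\sup_Uv\le C\sum_{i\ge0}\min\{\varepsilon T,2^{-i/N}\}\le CT^{1+\beta_2}\log(1/T).
\]
Finally, $u(0)\le b(0)+\mu v(0)$, and therefore
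\[
u(0)-\varphi(0)\le\frac{MT}2+CMT\big(T^{\beta_1}+T^{\beta_2}\log(1/T)\big).
\]
Any positive $\beta<\min\{\beta_1,\beta_2\}$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Choose $M\ge M_0$ with $m(T_0)\le MT_0$, and apply Lemma \ref{slab} successively at
$T=2^{-j}T_0$. The product $\prod_j(1+(2^{-j}T_0)^\beta)$ converges, so
$u-\varphi\le Cd$. The same argument for $-u$ gives $|u-\varphi|\le Cd$.

Let $x\in\Omega$ and $R=\frac13\dist_{F^\circ}(x,\partial\Omega)$. Then
$|u-\varphi(x)|\le CR$ in $\W_{2R}(x)$. By (F2), the mean of $F^p(\nabla u)$ over
$\W_R(x)$ is at most $C(1+\|f\|_{L^N})$. Also
$R\tau^{1/N}f^{**}(\tau)\le C\tau^{1/N-1/q}\|f\|_{L^q}$. Hence \eqref{est} bounds
$\nabla u$ in $\W_{R/2}(x)$, uniformly in $x$.
\end{proof}

\section{Lipschitz regularity of capacitary functions}\label{s:cap}

\begin{proof}[Proof of Theorem \ref{capacity}]
A minimizer $u$ exists by the direct method, using the Poincar\'e inequality if $G$ is
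bounded and the Sobolev inequality if $p<N$. It is unique by Lemma \ref{comp}, and
$0\le u\le1$ by truncation. Both $u$ and $1-u$ solve \eqref{eq} in $D$ with $f=0$, so (a)
follows from Corollary \ref{cor}.

For (b), let $(S,v)$ be either $(K,1-u)$ or $(\R^N\setminus G,u)$. We may assume that $S$
is nonempty. In both cases $v$ is a limit in $W^{1,p}_\loc(\R^N)$ of smooth functions
that vanish near $S$. Let $d=\dist_{F^\circ}(\cdot,S)$, and decrease $r_0$ so that
$\{0<d<r_0\}\subset D$. Put
\[
m(t)=\sup_{\{0<d<t\}}v,\qquad\gamma=\frac{N-1}{p-1}.
\]
We claim that, for $0<t\le T\le r_0$ and $0<r\le r_0$,
\begin{equation}\label{barrier}
m(t)\le m(T)\,\frac{t+r\omega(r)}{T}\Big(1+\frac Tr\Big)^\gamma .
\end{equation}
This is trivial if $t+r\omega(r)\ge T$, so assume the opposite. Let $0<d(x)<t$. Applying
Definition \ref{WD} at a point of $S$ nearest to $x$, we find $y$ with
$\W_r(y)\subset S$ and $F^\circ(x-y)<r+r\omega(r)+t$. Thus $x$ belongs to
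$U=\W_{r+T}(y)\setminus S$, and $U\subset\{0<d<T\}$. As in \cite{CMS}, we use the radial
barrier
\[
b=m(T)\,\Phi\big(F^\circ(\cdot-y)\big),\qquad
\Phi(\ell)=\frac{\int_r^\ell\tau^{-\gamma}d\tau}{\int_r^{r+T}\tau^{-\gamma}d\tau}.
\]
By \eqref{radial}, it solves \eqref{eq} in $U$ with $f=0$. It is nonnegative in $U$ and
equals $m(T)$ on $\partial\W_{r+T}(y)$. Hence $(v-b)_+\in W^{1,p}_0(U)$, and $v\le b$ by
Lemma \ref{comp}. Since $\Phi(\ell)\le\frac{\ell-r}T(1+T/r)^\gamma$, the claim follows.

Now let $r_j=2^{-j}r_0$, $\omega_j=\omega(r_j)$ and $t_j=r_j\sqrt{\omega_j}$. For
$t_{j+1}\le t\le t_j$, inequality \eqref{barrier} with $T=t_j$ and $r=r_{j+1}$ gives
\[
\frac{m(t)}t\le\frac{m(t_j)}{t_j}\big(1+\sqrt{\omega_{j+1}}\big)
\big(1+2\sqrt{\omega_j}\big)^\gamma .
\]
By \eqref{dini}, $\sum\sqrt{\omega_j}<\infty$. Therefore $m(t)\le Ct$ for $t\le t_0$, and
$v\le Cd$ in $D$.

Using both choices of $S$, we get
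$\min\{u,1-u\}\le C\dist_{F^\circ}(\cdot,\partial D)$. By (a), $\nabla u$ is bounded in
$D$. It vanishes a.e.\ outside $D$, which proves (b). The last assertion of the theorem
is proved in Appendix \ref{s:app}.
\end{proof}

\begin{remark}\label{examples}
Let $S$ be the closure of a bounded $C^{1,\alpha}$ domain, and let $\nu$ be the outer
normal at $x\in\partial S$. Then $S$ contains $x+w$ whenever $|w|$ is small and
$w\cdot\nu\le-C|w|^{1+\alpha}$. Take $e\in\partial F(\nu)$ and $y=x-r(1+\omega)e$ with
$0<\omega\le1$. Every point $x+w$ of $\W_r(y)$ satisfies $w\cdot\nu\le-r\omega F(\nu)$
and $|w|\le Cr$. So Definition \ref{WD} holds with $\omega(r)=C'r^\alpha$. If $S$ is the
complement of an open convex set, a supporting half-space shows that any $\omega$ is
admissible.
\end{remark}

\appendix
\section{Optimality of the exponents}\label{s:app}

\subsection{The Lorentz exponent}

\begin{proof}[Proof of Theorem \ref{sharp}]
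Write $x=(x_1,x')$. Choose $\psi\in C_c^\infty((-1,1)^N)$ with $|\nabla\psi|\le\frac12$
and $\psi(y)=cy_1$ on $[-\frac12,\frac12]^N$, for some $c>0$. For $j\ge1$ let
\[
\ell_j=2^{-j},\qquad\delta_j=\ell_j/j,\qquad
Q_j=(-\ell_j,\ell_j)\times(-\delta_j,\delta_j)^{N-1},
\]
so that $Q_{j+1}\subset\frac12Q_j$. Define
\[
u(x)=x_1+\sum_{j\ge1}\frac{\ell_j}j\,\psi\Big(\frac{x_1}{\ell_j},\frac{x'}{\delta_j}\Big).
\]
This function is smooth away from the origin and equals $x_1$ outside $Q_1$. On
$Q_j\setminus Q_{j+1}$, the terms of index less than $j$ are linear and those of larger
index vanish. There we have
\[
\partial_1u=1+c\sum_{i<j}\frac1i+\frac{\partial_1\psi}j\ge\frac12,\qquad
|\partial_ku|\le\frac12\ \ (k\ge2),\qquad|\partial_{11}u|\le\frac C{j\ell_j}.
\]
In particular, $\partial_1u$ is comparable to $\log(j+1)$ on that set. So
$u\in W^{1,p}_\loc(\R^N)$, and $\nabla u$ is essentially unbounded near the origin.

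Moreover $F(\nabla u)=\partial_1u$, so $z=e_1$ is admissible. Let
$f=-\partial_1\big((\partial_1u)^{p-1}\big)$. It vanishes outside $Q_1$, and
\[
|f|\le CB_j\ \text{ on }Q_j\setminus Q_{j+1},\qquad
B_j:=\frac{\log^{p-2}(j+1)}{j\ell_j}.
\]
Thus $f\in L^1$, and integration by parts along the lines $x'=\text{const}\ne0$ shows that
$u$ solves \eqref{eq} in $\R^N$.

The sequence $B_j$ is eventually increasing, so $f^*(\tau)\le CB_j$ for
$\tau\ge|Q_{j+1}|$. Also $|Q_j|\le4^N|Q_{j+1}|$, and
\[
|Q_j|^{1/N}B_j=2j^{-1-\frac{N-1}N}\log^{p-2}(j+1)=2j^{-1/s}\log^{p-2}(j+1).
\]
Therefore, for every $\gamma>s$,
\[
\int_0^\infty\big(\tau^{1/N}f^*(\tau)\big)^\gamma\frac{d\tau}\tau
\le C\sum_jj^{-\gamma/s}\log^{\gamma(p-2)}(j+1)<\infty .\qedhere
\]
\end{proof}

\begin{remark}\label{ortho}
Let $p>2$ and $F=\|\cdot\|_p$, so that
$f=-(p-1)\sum_k|\partial_ku|^{p-2}\partial_{kk}u$. Take the same $u$ with
$\delta_j=\ell_j\,j^{2/p-1}$. On $Q_j\setminus Q_{j+1}$ and for $k\ge2$, we have
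$|\partial_ku|\le j^{-2/p}$ and $|\partial_{kk}u|\le Cj^{-2/p}/\delta_j$. So again
$|f|\le CB_j$ there. Now
\[
|Q_j|^{1/N}B_j=2j^{-1-(1-2/p)(N-1)/N}\log^{p-2}(j+1)
\]
is summable. Hence $f\in L^{N,1}$, although $\nabla u$ is unbounded.
\end{remark}

\subsection{The Dini exponent}
We adapt the classical example which shows that a $C^1$ boundary does not suffice for the
Laplacian. Let $F$ be the Euclidean norm and $L=\log(1/|x|)$. Let $K$ be the closure of a
bounded domain with connected complement, smooth away from the origin, which coincides
near the origin with $\{x_N+2|x|/L\le0\}$. Let $G$ be a large ball, or $\R^N$ if $p<N$.

The normal $\nu$ to $\partial K$ has modulus of continuity $C/\log(1/r)$. Hence, for
$x\in\partial K$, the set $K$ contains $x+w$ whenever $|w|$ is small and
$-w\cdot\nu\ge C|w|/\log(1/|w|)$. If $0<\omega\le1$ and $x+w$ lies in the ball of radius
$r$ centred at $x-r(1+\omega)\nu$, then $|w|\le3r$ and
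\[
-w\cdot\nu\ge\frac{|w|^2+2r^2\omega}{2r(1+\omega)}\ge\frac{\sqrt\omega}2\,|w| .
\]
So the geometric requirement of Definition \ref{WD} holds with
$\omega(r)=C'/\log^2(1/r)$. This function satisfies
$\int_0\omega^\theta\,dr/r<\infty$ for every $\theta>\frac12$.

For small $a>0$, consider $v=x_NL^a+|x|L^{a-1}$. Near the origin $\nabla v\ne0$, and
\[
D^2v=\frac{L^{a-1}}{|x|}\Big(I-\frac{x\otimes x}{|x|^2}+O(a)+O(1/L)\Big).
\]
We have $\Delta_pv=|\nabla v|^{p-2}\tr(\mathcal A\,D^2v)$, where the eigenvalues of
$\mathcal A$ are $1$ and $p-1$. Therefore $\Delta_pv\ge0$ in a small punctured ball
$B\setminus\{0\}$, provided that $a$ is small.

On $K\cap\overline B$ we have $v\le0$, and $\{v\ge0\}\cap\partial B$ is a compact subset
of $G\setminus K$. On that subset $1-u$ has a positive minimum, by the strong maximum
principle. The comparison principle for the $p$-Laplacian gives $1-u\ge cv$ in
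$B\setminus K$. In particular,
\[
1-u(te_N)\ge c\,t\log^a(1/t)\qquad\text{for small }t>0.
\]
Since $u=1$ on $K$ and $0\in K$, the capacitary function is not Lipschitz. This proves
the last assertion of Theorem \ref{capacity}.

\end{document}
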